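\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathscr B}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Exponential mixing by tangential boundary control\\ of the Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a passive scalar in a viscous fluid that is stirred only by sliding the wall of its container along itself. In every smooth bounded domain in two or three dimensions, and for every viscosity, we find finitely many wall motions which, applied in random order, almost surely mix all $H^1$ initial data exponentially fast. The velocity solves the Navier--Stokes equations without body force and is bounded in every $C^m$ norm. With a diffusivity $\kappa$, the scalar is dissipated on the optimal time scale $|\log\kappa|$. The proof uses normal derivatives of adjoint Stokes states as tangential controls, together with a positive commutator estimate for a logarithmic functional that contains the distance to the wall.
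\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded connected open set whose boundary $\Gamma$ is of class $C^\infty$. A fluid of viscosity $\nu>0$ starts from rest and is driven by a wall velocity $\bm u$ with $\bm u\cdot\bm n=0$:
\begin{equation}\label{NS}
\begin{aligned}
\partial_t\bm y+\bm y\cdot\nabla\bm y-\nu\Delta\bm y+\nabla p&=0&&\text{in }\Omega,\\
\nabla\cdot\bm y&=0&&\text{in }\Omega,\\
\bm y&=\bm u&&\text{on }\Gamma.
\end{aligned}
\end{equation}
It carries a scalar $\theta$ of mean zero,
\begin{equation}\label{AD}
\partial_t\theta+\bm y\cdot\nabla\theta=\kappa\Delta\theta,\qquad \theta(0)=\theta_0,
\end{equation}
where $\kappa\ge0$, and $\partial_{\bm n}\theta=0$ on $\Gamma$ if $\kappa>0$. For $\kappa=0$, mixing is measured in the norm $\|\cdot\|_{-1}$ of the dual of $H^1(\Omega)$. We ask whether a single control $\bm u$, bounded together with its derivatives, can achieve
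\begin{equation}\label{goal}
\|\theta(t)\|_{-1}\le Ce^{-ct}\|\theta_0\|_{H^1(\Omega)}\qquad\text{for all $t\ge0$ and all $\theta_0$ of mean zero.}
\end{equation}

Flows driven by sliding walls have been a basic model of chaotic advection since the work of Aref and Balachandar \cite{AB} and Chaiken et al.\ \cite{CCTT}. Experiments and model computations by Gouillart, Thiffeault and their coauthors \cite{Gou,TGD} indicate that a resting wall slows mixing to an algebraic rate and that a moving wall can restore exponential decay. Hu \cite{Hu} and Hu and Wu \cite{HW} treated mixing by boundary actuation as an optimal control problem on a finite time interval. To our knowledge, \eqref{goal} has not been proved for any wall-driven flow, even when inertia is neglected.

The known exponential mixers are of other kinds. Alberti, Crippa and Mazzucato \cite{ACM} and Yao and Zlato\v s \cite{YZ} prescribe a velocity adapted to the initial datum. The fields of Elgindi and Zlato\v s \cite{EZ} mix all regular data in a cube, but they are not Lipschitz. On manifolds without boundary there are Lipschitz time-periodic examples \cite{ELM} and general criteria for random flows \cite{DKK,BCG,DD}. For solutions of the fluid equations, the closest results are those of Bedrossian, Blumenthal and Punshon-Smith \cite{BBP1,BBP2} and Cooperman and Rowan \cite{CR}. They concern the torus with a stochastic body force, and the three-dimensional results of \cite{BBP1,BBP2} use a regularized equation.

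In this work we prove \eqref{goal} for every $\Omega$ and every $\nu$. The control is a random sequence of short strokes separated by pauses of a fixed length. For the same control we obtain
\[
\E\|\theta(t)\|_{L^2(\Omega)}^2\le 2e^{-ct/|\log\kappa|}\|\theta_0\|_{L^2(\Omega)}^2,\qquad 0<\kappa\le\tfrac12 .
\]
The strokes may have any strength if $d=2$. If $d=3$ we take them small, so that the solution of \eqref{NS} stays smooth.

The first difficulty is that tangential controls do not observe the adjoint pressure. The usual unique continuation argument is therefore not available to show that they generate enough interior motions; see the discussion in \cite{LPT}. We start instead from the analysis of tangential Dirichlet control by Gong, Hu, Mateos, Singler and Zhang \cite{GHMSZ}, which has since been used for several discretizations (see, e.g., \cite{CLZ}). In their transposition formula the pressure cancels against tangential data, and their optimality condition makes the normal derivative of the adjoint state the control. In Section~\ref{sec:stokes} we apply this to the adjoint state of a point force. With a Rellich-type weight, its normal derivative is a control whose effect at the location of the force has a definite sign.

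The second difficulty is that $\Gamma$ is invariant under the flow. Scalar gradients normal to the wall are contracted on average (Remark~\ref{rem:wall}), so the expansion condition of \cite{DD} fails there. We compensate by adding a multiple of the logarithm of the distance to the wall to the logarithmic Fourier functional used by L\'eger \cite{Leg}. The sum increases on average for every scalar. This yields a contraction in a weighted Sobolev norm of small negative order, and the contraction survives the perturbation caused by the memory of the fluid. Negative norms of small order were used for random flows without boundary in \cite{CDG,DD}, and our symbol calculus follows DeWitt and Dolgopyat \cite{DD}. The entropy argument for Lyapunov exponents goes back to Furstenberg \cite{Fur} and Baxendale \cite{Bax}. Weighting the exponents of different invariant sets is a device from persistence theory \cite{BS}.

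The control is defined in Section~\ref{sec:protocol}, and the mixing estimates are proved in Section~\ref{sec:mix}. Section~\ref{sec:ex} gives a concrete protocol and shows that \eqref{goal} fails for flows bounded in $C^2$ if an open part of the wall never moves.

\section{Analysis of the Tangential Dirichlet Problem}\label{sec:stokes}

We write $\|\cdot\|_m$ for the norm of $H^m(\Omega)$, $(\cdot,\cdot)$ for the $L^2$ inner product, and $L^2_0(\Omega)$ for the square integrable functions of mean zero. We use the convention $(\nabla\bm w)_{ij}=\partial_jw_i$ and denote the real trace-free matrices by $\mathfrak{sl}_d$. The control space is
\[
\bm U=\{\bm g\in C^\infty(\Gamma)^d:\ \bm g\cdot\bm n=0\}.
\]
For $\bm g\in\bm U$, let $\bm w=S\bm g$ solve
\[
-\Delta\bm w+\nabla p=0,\quad\nabla\cdot\bm w=0\quad\text{in }\Omega,\qquad\bm w=\bm g\quad\text{on }\Gamma .
\]
By elliptic regularity \cite[Section IV.6]{Galdi}, $S$ is continuous from $\bm U$ to $C^\infty(\overline\Omega)^d$, and
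$\|S\bm g\|_{C^1}\le C\|S\bm g\|_{W^{2,4}}\le C\|\bm g\|_{C^2}$.

If a divergence-free field $\bm z$ vanishes on an open part of $\Gamma$, then on that part
\begin{equation}\label{shear}
\nabla\bm z=\partial_{\bm n}\bm z\otimes\bm n,\qquad\partial_{\bm n}\bm z\cdot\bm n=\nabla\cdot\bm z=0 .
\end{equation}
The first lemma is the tangential transposition formula of \cite{GHMSZ}, in the easier setting of a smooth domain.

\begin{lemma}\label{lem:transp}
For every compact $K\subset\Omega$ and every $\bm g\in\bm U$ we have $\|S\bm g\|_{C^1(K)}\le C_K\|\bm g\|_{L^2(\Gamma)}$.
\end{lemma}
\begin{proof}
Given $\bm f\in L^2(\Omega)^d$, let $-\Delta\bm z+\nabla q=\bm f$, $\nabla\cdot\bm z=0$ and $\bm z|_\Gamma=0$. Since $(\nabla S\bm g,\nabla\bm z)=0$,
\[
(S\bm g,\bm f)=-\int_\Gamma\bm g\cdot(\partial_{\bm n}\bm z-q\bm n)=-\int_\Gamma\bm g\cdot\partial_{\bm n}\bm z .
\]
From $\|\bm z\|_2\le C\|\bm f\|_0$ we get $\|S\bm g\|_0\le C\|\bm g\|_{L^2(\Gamma)}$. The components of $S\bm g$ are biharmonic, so interior estimates finish the proof.
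\end{proof}

\subsection{Velocities generated by tangential controls}

\begin{theorem}\label{thm:vel}
For every $x_0\in\Omega$, the map $\bm g\mapsto(S\bm g)(x_0)$ from $\bm U$ to $\R^d$ is onto.
\end{theorem}
\begin{proof}
Take $x_0=0$ and $\bm a\in\R^d\setminus\{0\}$. The fundamental solution of the Stokes system is
\[
\mathbb F=\frac1{4\pi}\Big(-\log|x|\,I+\frac{x\otimes x}{|x|^2}\Big)\quad(d=2),\qquad
\mathbb F=\frac1{8\pi}\Big(\frac I{|x|}+\frac{x\otimes x}{|x|^3}\Big)\quad(d=3).
\]
The flux of $\mathbb F\bm a$ through $\Gamma$ is zero, so there is a smooth Stokes flow $\bm r$ in $\Omega$ with the same boundary values. The adjoint state $\bm z=\mathbb F\bm a-\bm r$ vanishes on $\Gamma$. Put
\[
\bm w_{\bm a}=-x\cdot\nabla\bm z-(d-2)\bm z=
\begin{cases}
x\cdot\nabla\bm r+\bm a/(4\pi),&d=2,\\
x\cdot\nabla\bm r+\bm r,&d=3.
\end{cases}
\]
The last expression shows that $\bm w_{\bm a}$ is a smooth Stokes flow in all of $\Omega$. By \eqref{shear}, its trace $-(x\cdot\bm n)\partial_{\bm n}\bm z$ belongs to $\bm U$. As $\bm w_{\bm a}$ is linear in $\bm a$, it suffices to prove $\bm a\cdot\bm w_{\bm a}(0)>0$.

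This is clear for $d=2$. For $d=3$, extend $\bm r$ by $\mathbb F\bm a$ outside $\Omega$. The extension is Lipschitz, divergence-free and $O(|x|^{-1})$ at infinity. It can therefore be used as a test function for $\mathbb F\bm a$, the error from a cutoff at radius $R$ being $O(R^{-1})$. Hence
\[
\bm a\cdot\bm r(0)=\int_{\R^3}\nabla(\mathbb F\bm a):\nabla\bm r=\int_{\R^3}|\nabla\bm r|^2+\int_\Omega\nabla\bm z:\nabla\bm r .
\]
The last integral vanishes, because $\bm z\in W^{1,1}_0(\Omega)^3$ is divergence-free and $\bm r$ is a smooth Stokes flow in $\Omega$. The remaining integral is positive.
\end{proof}

\subsection{Velocity gradients generated by tangential controls}

\begin{theorem}\label{thm:jet}
There is $x_0\in\Omega$ such that $\bm g\mapsto\big((S\bm g)(x_0),\nabla(S\bm g)(x_0)\big)$ maps $\bm U$ onto $\R^d\times\mathfrak{sl}_d$.
\end{theorem}
\begin{proof}
We first treat the half-space $\{x_d>0\}$ and the point $e_d$, identifying $\R^{d-1}$ with $\{x_d=0\}$. For $k\in\R^{d-1}\setminus\{0\}$ and $c\in\mathbb C^{d-1}$, set $\zeta=(ik,-|k|)$ and $\mu=-ik\cdot c/|k|$. Then
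\[
(c-x_d\mu\zeta)e^{\zeta\cdot x}
\]
is a Stokes flow with tangential trace $ce^{ik\cdot x'}$. By Fourier synthesis, each $h\in C_c^\infty(\R^{d-1})^{d-1}$ is the trace of a Stokes flow $\bm W_h$ with finite Dirichlet integral. It is the only such flow \cite[Section IV.3]{Galdi}.

Suppose $(a,A)\in\R^d\times\mathfrak{sl}_d$ satisfies $a\cdot\bm W_h(e_d)+A:\nabla\bm W_h(e_d)=0$ for all $h$. Then
\[
a\cdot c+\big[c\cdot A\zeta-\mu\,\zeta\cdot(a+Ae_d)\big]-\mu\,\zeta\cdot A\zeta=0\qquad\text{for all }k,\ c .
\]
The three terms are homogeneous in $k$ of degrees $0$, $1$ and $2$, so each vanishes. The first gives $a=a_de_d$. The real and imaginary parts of $\zeta\cdot A\zeta=0$ give $A+A^\top=2A_{dd}I$, so $A$ is skew-symmetric. With $b=Ae_d$ and real $c$, the second term gives
\[
|k|^2\,c\cdot b+(k\cdot c)(k\cdot b)=0,\qquad c\cdot Ak=a_d\,k\cdot c .
\]
Taking $c=k$ yields $b=0$ and $a_d=0$, and then $A=0$. We can therefore fix finitely many $h$ for which the pairs $(\bm W_h(e_d),\nabla\bm W_h(e_d))$ form a basis of $\R^d\times\mathfrak{sl}_d$.

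Now choose coordinates with $0\in\Gamma$ and inner normal $e_d$ at $0$. On any fixed ball and for small $\varepsilon$, the set $\Omega_\varepsilon=\varepsilon^{-1}\Omega$ is given by $x_d>\phi_\varepsilon(x')$, where $\phi_\varepsilon\to0$ in $C^\infty_{\rm loc}$. Take $\psi\in C_c^\infty(\R)$ with $\psi(0)=0$ and $\psi'(0)=1$. The field
\[
\bm G=\big(\psi'(x_d)h,\,-\psi(x_d)\nabla'\cdot h\big)
\]
is divergence-free and has trace $h$. Let $\bm G_\varepsilon$ be its push-forward under the volume-preserving map $x\mapsto x+\phi_\varepsilon(x')e_d$. Then $\bm G_\varepsilon$ is divergence-free, is tangent to $\partial\Omega_\varepsilon$, and tends to $\bm G$ in $C_c^\infty$.

Let $\bm W_\varepsilon$ be the Stokes flow in $\Omega_\varepsilon$ with the trace of $\bm G_\varepsilon$, and extend $\bm W_\varepsilon-\bm G_\varepsilon$ by zero. The Dirichlet integral of this difference is at most that of $\bm G_\varepsilon$, and the difference vanishes on a fixed ball in the lower half-space. It is thus bounded in $H^1_{\rm loc}(\R^d)$. Adding $\bm G$ to any weak limit gives a Stokes flow in the half-space with trace $h$ and finite Dirichlet integral, which must be $\bm W_h$. By interior estimates, $\bm W_\varepsilon\to\bm W_h$ in $C^1$ near $e_d$. Hence $x_0=\varepsilon e_d$ has the required property for small $\varepsilon$.
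\end{proof}

\section{Formulation of the Stirring Protocol}\label{sec:protocol}

Fix a time profile $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$, and wall modes $\bm g_1,\bm g_2,\ldots\in\bm U$ such that
\begin{itemize}
\item[(A1)] $\sum_k\|\bm g_k\|_{C^m}<\infty$ for every $m$;
\item[(A2)] the span of the $\bm g_k$ is dense in $\bm U$ for the uniform norm;
\item[(A3)] if $d=3$, then $\sum_k\|\bm g_k\|_{C^2}\le c_0$, where $c_0=c_0(\Omega,\nu,\chi)>0$ is small enough for (N1) below.
\end{itemize}
Such modes are obtained by rescaling any dense sequence. Put $\bm w_k=S\bm g_k$ and $\mathcal W=\operatorname{span}\{\bm w_k\}$. By (A2), Lemma~\ref{lem:transp} and Theorems~\ref{thm:vel} and~\ref{thm:jet},
\begin{equation}\label{span0}
\{\bm w(x):\bm w\in\mathcal W\}=\R^d\qquad\text{for all }x\in\Omega,
\end{equation}
and there are a ball $\mathcal O\subset\Omega$ and finitely many $\bm v_i\in\mathcal W$ such that
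\begin{equation}\label{span1}
\text{the pairs }(\bm v_i(x),\nabla\bm v_i(x))\text{ form a basis of }\R^d\times\mathfrak{sl}_d\text{ for all }x\in\mathcal O .
\end{equation}

Let $Q=[-1,1]^{\mathbb N}$ carry the product topology and the product of the uniform distributions. It is compact, and nonempty open sets have positive probability. For $\xi=(\xi^k)\in Q$ put $\bm g(\xi)=\sum_k\xi^k\bm g_k$. A \emph{$\delta$-rounding} is a Borel map $\xi\mapsto\xi^\flat$ of $Q$ into itself with $\|\bm g(\xi^\flat)-\bm g(\xi)\|_{C^2}\le\delta$. The identity is one. By compactness, for each $\delta>0$ there is also one with finite range.

Let $\xi_0,\xi_1,\ldots$ be independent samples from $Q$, and let $T\ge1$. Our control is
\begin{equation}\label{control}
\bm u(t)=\sum_{n\ge0}\chi(t-nT)\,\bm g(\xi_n^\flat).
\end{equation}
We also consider the \emph{quasi-steady model}, which neglects inertia. In this model $T=1$ and
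\begin{equation}\label{QS}
\bm y(t)=S\bm g(\xi_n^\flat)\qquad\text{for }n\le t<n+1 .
\end{equation}

We use two classical facts about strong solutions of \eqref{NS}; see \cite[Chapter III]{Temam} and \cite{Hey}. Subtracting the smooth field $S\bm u$ reduces the boundary condition to the homogeneous one.
\begin{itemize}
\item[(N1)] There are $r_0,\lambda,C>0$ with the following property. If $\xi\in Q$, $\bm u=\chi\bm g(\xi)$, and $\bm y(0)\in H_0^1(\Omega)^d$ is divergence-free with $\|\bm y(0)\|_1\le r_0$, then there is a unique global strong solution, and $\|\bm y(t)\|_1\le Ce^{-\lambda t}$. For $d=3$ this is the small data theorem.
\item[(N2)] If $\bm u$ is smooth and a strong solution satisfies $\|\bm y\|_1\le K$ on $[t-1,t]$, then $\|\bm y(t)\|_m$ is bounded in terms of $m$, $K$ and finitely many derivatives of $\bm u$.
\end{itemize}
We may assume $\lambda\le\nu\lambda_1$, where $\lambda_1$ is the first Dirichlet eigenvalue of $-\Delta$.

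Fix an open ball containing $\overline\Omega$. We extend all velocity fields to fields supported in this ball by one linear operator that is bounded in every $C^m$. Their flows then belong to the group $\mathcal G$ of smooth diffeomorphisms $\Phi$ of $\R^d$ that equal the identity outside the ball, map $\Omega$ onto itself, and satisfy $\det D\Phi=1$ in $\Omega$. By Gr\"onwall's lemma, a bound on the fields in $L^1_tC^{m+1}_x$ bounds the flows and their inverses in $C^{m+1}$. Under such a bound, the flow depends Lipschitz continuously in $C^m$ on the field in $L^1_tC^m_x$.

Let $\bm Y_\xi$ be the solution in (N1) that starts from rest. Let $\Phi_{\xi,t}$ be its flow, and let $\Phi_\xi=\lim_{t\to\infty}\Phi_{\xi,t}$ be the total effect of one stroke.

\begin{lemma}\label{lem:stroke}
\leavevmode
\begin{itemize}
\item[(a)] The map $\xi\mapsto\Phi_\xi\in\mathcal G$ is well defined and continuous in every $C^m$, and $\Phi_0=\id$.
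\item[(b)] Near $\xi=0$, the derivatives $\partial_{\xi^k}\Phi_\xi$ exist and are continuous with values in $C^1(\overline\Omega)^d$. At $\xi=0$ they equal $\bm w_k$.
\item[(c)] For large $T$, the solution of \eqref{NS} from rest with the control \eqref{control} is global, and
$\|\bm y(nT+t)\|_{C^m}\le C_me^{-\lambda t/2}$ for $0\le t\le T$. Its flow $\widetilde\Phi_n$ from time $nT$ to time $(n+1)T$ satisfies
\[
\|\widetilde\Phi_n-\Phi_{\xi_n}\|_{C^2}\le C(e^{-\lambda T}+\delta)^{1/2}.
\]
The constants do not depend on $n$, $T$, the rounding or the samples.
\end{itemize}
\end{lemma}
\begin{proof}
If $Ce^{-\lambda T}\le r_0$, then (N1) applies successively on the intervals $[nT,(n+1)T]$. Extend $\bm y$ and $\bm Y_\xi$ by zero to $t<0$. By (N2), they are bounded in every $H^m$. The inequality
\begin{equation}\label{interp}
\|\bm v\|_{C^m}\le C\|\bm v\|_0^{1/2}\|\bm v\|_{2m+4}^{1/2}
\end{equation}
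gives the first bound in (c), and also $\|\bm Y_\xi(t)\|_{C^m}\le C_me^{-\lambda t/2}$. In particular, $\Phi_\xi$ exists and belongs to $\mathcal G$.

Let $\bm y'$ be any solution as in (N1), with parameter $\xi'$. Put $\bm w=\chi S(\bm g(\xi')-\bm g(\xi))$ and $\bm v=\bm y'-\bm Y_\xi-\bm w$. Then $\bm v$ vanishes on $\Gamma$, and for some pressure $q$,
\[
\partial_t\bm v-\nu\Delta\bm v+\bm y'\cdot\nabla\bm v+\bm v\cdot\nabla\bm Y_\xi+\nabla q
=-\partial_t\bm w-\bm y'\cdot\nabla\bm w-\bm w\cdot\nabla\bm Y_\xi .
\]
The right side vanishes for $t\ge1$, and $\|\nabla\bm Y_\xi\|_{L^\infty}$ is integrable in time. Testing with $\bm v$ gives
\[
\|\bm y'(t)-\bm Y_\xi(t)\|_0\le Ce^{-\lambda t}\big(\|\bm y'(0)\|_0+\|\bm g(\xi')-\bm g(\xi)\|_{C^2}\big).
\]
We combine this with \eqref{interp}. The choice $\bm y'=\bm Y_{\xi'}$ proves (a). The choice $\bm y'=\bm y(nT+\cdot)$ on $[0,T]$ proves (c), since $\|\bm y(nT)\|_0\le Ce^{-\lambda T}$ and $\int_T^\infty\|\bm Y_\xi\|_{C^2}\,dt\le Ce^{-\lambda T/2}$.

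For (b), let $X$ be the space of divergence-free fields $\bm v$ that vanish on $\Gamma$ and at $t=0$ and satisfy
\[
e^{\lambda't}\bm v\in L^4(0,\infty;W^{2,4})\cap W^{1,4}(0,\infty;L^4),
\]
with a small $\lambda'>0$. By maximal regularity \cite{GS}, the unsteady Stokes operator is an isomorphism from $X$ onto the solenoidal fields in $e^{-\lambda't}L^4(0,\infty;L^4)$. The Helmholtz projection of the convection term is a bounded bilinear map into that space, because $W^{2,4}\subset C^1$. We apply the implicit function theorem to $\bm v=\bm Y-\chi S\bm g$. It shows that $\bm Y\in L^1(0,\infty;C^1)$ depends smoothly on $\bm g$ when $\|\bm g\|_{C^2}$ is small. Together with the continuity of $\xi\mapsto\bm Y_\xi$ in $L^1(0,\infty;C^2)$, this gives the existence and continuity in $C^1$ of
\[
\partial_{\xi^k}\Phi_\xi=D\Phi_\xi\int_0^\infty(D\Phi_{\xi,t})^{-1}\,\big(\partial_{\xi^k}\bm Y_\xi(t)\big)\circ\Phi_{\xi,t}\,dt .
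\]
At $\xi=0$ the integrand is the unsteady Stokes flow from rest with boundary values $\chi\bm g_k$. Its time integral is a steady Stokes flow with boundary values $\bm g_k$, and so equals $\bm w_k$.
\end{proof}

\begin{remark}\label{rem:QS}
In the quasi-steady model, let $\Phi_\xi$ be the time-one flow of $S\bm g(\xi)$. Then (a) and (b) hold without (A3), the velocity is bounded in every $C^m$, and \eqref{interp} gives $\|\widetilde\Phi_n-\Phi_{\xi_n}\|_{C^2}\le C\delta^{1/2}$. These facts replace Lemma~\ref{lem:stroke} in the next section.
\end{remark}

\section{Mixing Analysis}\label{sec:mix}

\subsection{Main result}

\begin{theorem}\label{main}
Assume (A1)--(A3). There are $T_0,\delta,\gamma>0$ such that the following holds for every $T\ge T_0$ and every $\delta$-rounding. The solution of \eqref{NS} from rest with the control \eqref{control} is bounded in every $C^m(\overline\Omega)$, uniformly in time and in the samples. Moreover:
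\begin{itemize}
\item[(a)] Let $\kappa=0$. There is a random variable $D$ with $\E D^{10}<\infty$ such that, almost surely,
\[
\|\theta(t)\|_{-1}\le De^{-\gamma t/T}\|\theta_0\|_1\qquad\text{for all }t\ge0\text{ and all }\theta_0\in H^1(\Omega)\cap L^2_0(\Omega).
\]
\item[(b)] There is $c>0$ such that, for all $0<\kappa\le1/2$, $\theta_0\in L^2_0(\Omega)$ and $t\ge0$,
\[
\E\|\theta(t)\|_0^2\le2e^{-ct/|\log\kappa|}\|\theta_0\|_0^2 .
\]
\end{itemize}
Under (A1) and (A2) alone, (a) and (b) hold for the quasi-steady model \eqref{QS} with $T=1$ and small $\delta$.
\end{theorem}

Choosing a rounding with finite range and one sample sequence with $D<\infty$, we obtain a deterministic statement.

\begin{corollary}
For every $\Omega$ and $\nu$ there are $T\ge1$, finitely many profiles $\bm u_1,\dots,\bm u_r\in\bm U$ and a sequence $(i_n)$ such that the control $\bm u(t)=\sum_n\chi(t-nT)\bm u_{i_n}$ satisfies \eqref{goal}.
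\end{corollary}

\begin{remark}
Apart from the constants, both time scales are optimal for uniformly Lipschitz velocities. For such a velocity $\|\theta(t)\|_1\le e^{Ct}\|\theta_0\|_1$. If $\kappa=0$, this gives $\|\theta(t)\|_{-1}\ge e^{-Ct}\|\theta_0\|_0^2/\|\theta_0\|_1$. If $\kappa>0$, it gives $\|\theta_0\|_0^2-\|\theta(t)\|_0^2\le C\kappa e^{Ct}\|\theta_0\|_1^2$.
\end{remark}

\subsection{Preliminary material}

Fix $\rho\in C^\infty(\R^d)$ that is positive in $\Omega$, negative outside $\overline\Omega$, and equal to the signed distance near $\Gamma$. Let $\Sp$ be the unit sphere of $\R^d$. For $\Phi\in\mathcal G$ define
\[
J_\Phi=\frac{\rho\circ\Phi}{\rho},\qquad
\widehat\Phi(x,\eta)=\Big(\Phi(x),\frac{D\Phi(x)^{-\top}\eta}{|D\Phi(x)^{-\top}\eta|}\Big),\quad\eta\in\Sp .
\]
The function $J_\Phi$ extends across $\Gamma$ as a smooth positive function. The $C^1$ norm of $\log J_\Phi$ is controlled by the $C^2$ norms of $\Phi^{\pm1}$, and $J_\Phi\to1$ in $C^1$ as $\Phi\to\id$ in $C^2$. On $\Gamma$, $J_\Phi$ is the stretching factor in the normal direction. Since $\det D\Phi=1$ on $\overline\Omega$, the Jacobians for the natural measures are
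\begin{equation}\label{jac}
\operatorname{Jac}(\Phi|_\Gamma)=J_\Phi^{-1},\qquad
\operatorname{Jac}(\widehat\Phi|_{\Omega\times\Sp})=|D\Phi^{-\top}\eta|^{-d}.
\end{equation}
We write $\Phi^{(n)}=\Phi_{\xi_{n-1}}\circ\dots\circ\Phi_{\xi_0}$. A finite measure $\mu$ is \emph{stationary} for a random map $F_\xi$ if $\E(F_\xi)_*\mu=\mu$.

If $A$ and $A'$ are identically distributed real random variables, then
\begin{equation}\label{cob}
\E(A'-A)^+=\E(A'-A)^- .
\end{equation}
This is clear after truncating both variables at $\pm n$, and monotone convergence gives the general case.

\begin{lemma}\label{lem:entropy}
Let $(Y,F_\xi)$ be $(\Gamma,\Phi_\xi)$ or $(\Omega\times\Sp,\widehat\Phi_\xi)$. Let $X_k=\partial_{\xi^k}F_\xi|_{\xi=0}$, and let $Y_0$ be the set where these vector fields span the tangent space. Let $\mu$ be a stationary probability measure on $Y$.
\begin{itemize}
\item[(a)] The singular part $\mu_s$ of $\mu$ is stationary, and $\mu_s(Y_0)=0$.
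\item[(b)] If $\mu_s=0$, then either $\int\E\log\operatorname{Jac}F_\xi\,d\mu<0$, or $\int X_k\varphi\,d\mu=0$ for all $k$ and all $\varphi\in C_c^\infty(Y)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The averaged image of $\mu-\mu_s$ is absolutely continuous, is bounded by $\mu$, and has the mass of $\mu-\mu_s$. It therefore equals $\mu-\mu_s$, so $\mu_s$ is stationary. If $Z$ is a null set that carries $\mu_s$, it follows that $\mathbb P(F_\xi y\in Z)=1$ for $\mu_s$-almost every $y$.

Let $y\in Y_0$. By Lemma~\ref{lem:stroke}(b), on a neighborhood of $0\in Q$ the map $\xi\mapsto F_\xi y$ is a local diffeomorphism in $\dim Y$ suitably chosen coordinates. By Fubini's theorem, $F_\xi y\notin Z$ for almost every $\xi$ in that neighborhood. Thus $\mathbb P(F_\xi y\in Z)<1$, and so $\mu_s(Y_0)=0$.

(b) Let $h$ be the density of $\mu$, and let $y$ have law $\mu$ and be independent of $\xi$. The random variable
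\[
R=h(F_\xi y)\operatorname{Jac}F_\xi(y)/h(y)
\]
is almost surely positive, and $\E R\le1$ by a change of variables. Hence $(\log R)^+$ is integrable. Since $\log\operatorname{Jac}F_\xi$ is bounded, \eqref{cob} shows that $\log h(F_\xi y)-\log h(y)$ is integrable with mean zero. Therefore
\[
\int\E\log\operatorname{Jac}F_\xi\,d\mu=\E\log R\le\E R-1\le0 .
\]
Equality forces $R=1$ almost surely. In that case, for almost every $\xi$, the probability densities $(h\circ F_\xi)\operatorname{Jac}F_\xi$ and $h$ agree almost everywhere on $\{h>0\}$, and hence on $Y$. So $F_\xi$ preserves $\mu$ for almost every $\xi$, and by continuity for every $\xi$. Differentiating $\int\varphi\circ F_\xi\,d\mu$ at $\xi=0$ gives the second alternative.
\end{proof}

Next we introduce the operators. Scalars on $\Omega$ are extended by zero, and $\|\cdot\|$ denotes the norm of $L^2(\R^d)$ or the corresponding operator norm. Let $\Lambda=(1-\Delta)^{1/2}$ on $\R^d$, so that $\|f\|_{H^s}=\|\Lambda^sf\|$. We recall from \cite[Section 1.4.4]{Gris} that
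\begin{equation}\label{hardy}
\|\rho^{-1/4}\varphi\|_0+\|1_\Omega\varphi\|_{H^{1/4}}\le C\|\varphi\|_{1/4}.
\end{equation}
By duality and interpolation, multiplication by $1_\Omega$ is bounded on $H^s(\R^d)$ for $|s|\le1/4$.

Let $M\ge2$ be a constant, to be fixed in Step~3. For $\Phi\in\mathcal G$ and complex $z$, set
\begin{gather*}
\T_\Phi f=\big((\det D\Phi)^{-1/2}f\big)\circ\Phi^{-1},\qquad
\mathcal R_\Phi(z)=\Lambda^{-z}\,\T_\Phi J_\Phi^{-Mz}\,\Lambda^z,\\
\B_\Phi=\T_\Phi^*(\log\Lambda)\T_\Phi-\log\Lambda+M\log J_\Phi .
\end{gather*}
The operator $\T_\Phi$ is unitary on $L^2(\R^d)$, and it acts on $L^2(\Omega)$ by $f\mapsto f\circ\Phi^{-1}$. Directly from the definitions,
\begin{equation}\label{cocycle}
\B_{\Psi\circ\Phi}=\B_\Phi+\T_\Phi^*\B_\Psi\T_\Phi .
\end{equation}

\begin{lemma}\label{lem:op}
\leavevmode
\begin{itemize}
\item[(a)] The operator $\B_\Phi$ extends to a bounded self-adjoint operator on $L^2(\R^d)$, and
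\[
\big|\,\|\mathcal R_\Phi(s)f\|^2-\|f\|^2+2s(\B_\Phi f,f)\big|\le Cs^2\|f\|^2,\qquad0\le s\le\tfrac12 .
\]
Both $C$ and $\|\B_\Phi\|$ are bounded in terms of $M$ and the $C^2$ norms of $\Phi^{\pm1}$.
\item[(b)] There is $\varepsilon_0=\varepsilon_0(M)>0$ such that every $\Psi\in\mathcal G$ with $\|\Psi-\id\|_{C^2}\le\varepsilon_0$ satisfies $\|\mathcal R_\Psi(s)\|\le e^{s/4}$ for $0\le s\le1$, and $\B_\Psi\ge-\frac14$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) For $|z|\le1$, the operator $\T_\Phi J_\Phi^{-Mz}$ and its adjoint are uniformly bounded on $H^1(\R^d)$ by the chain rule. The operator is therefore uniformly bounded on $H^s(\R^d)$ for $|s|\le1$, and $\mathcal R_\Phi(z)$ is uniformly bounded on $L^2(\R^d)$. Its matrix elements between Schwartz functions are holomorphic, so $\mathcal R_\Phi$ is holomorphic in operator norm for $|z|<1$. On Schwartz functions we compute $\mathcal R_\Phi(0)=\T_\Phi$ and $\mathcal R_\Phi'(0)=-\T_\Phi\B_\Phi$. Cauchy's estimates give (a).

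(b) The adjoint of $\T_\Psi J_\Psi^{-Ms}$ is $\varphi\mapsto J_\Psi^{-Ms}(\det D\Psi)^{1/2}\,\varphi\circ\Psi$. For small $\varepsilon_0$, its norm is at most $e^{s/8}$ on $L^2$ and at most $e^{1/8}$ on $H^1$. By interpolation its norm on $H^s$ is at most $e^{s/4}$, which is the first claim. The second follows from (a) as $s\downarrow0$.
\end{proof}

\subsection{Proof of the main result}

The proof has seven steps. In Steps 1--4 we show that $\E\B_{\Phi^{(n)}}$ is positive definite on $L^2_0(\Omega)$ for some $n$. Steps 5--7 turn this into the two decay estimates.

\subsubsection{Step 1: Estimate for the normal stretching at the wall.}

\begin{lemma}\label{lem:wall}
There is $\lambda_\Gamma>0$ such that $\int\E\log J_{\Phi_\xi}\,d\mu\ge\lambda_\Gamma$ for every stationary probability measure $\mu$ on $\Gamma$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:entropy} with $X_k=\bm g_k$. By (A2) we have $Y_0=\Gamma$, so $\mu$ is absolutely continuous. Suppose that $\int\bm g_k\cdot\nabla_\Gamma\varphi\,d\mu=0$ for all $k$ and $\varphi$. Then (A2) gives $\int|\nabla_\Gamma\varphi|^2d\mu=0$. This is impossible, since $\sum_i|\nabla_\Gamma x_i|^2=d-1$. Hence $\int\E\log J_{\Phi_\xi}\,d\mu>0$ by \eqref{jac}. The lower bound is uniform because the stationary probability measures form a weakly compact set.
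\end{proof}

\begin{remark}\label{rem:wall}
On $\Gamma$ we have $|D\Phi^{-\top}\bm n|=J_\Phi^{-1}$. Thus conormal frequencies are contracted on average. This is the reason for the term $M\log J_\Phi$ in $\B_\Phi$.
\end{remark}

\subsubsection{Step 2: Estimate for the stretching in the interior.}

\begin{lemma}\label{lem:interior}
Every stationary probability measure $\mu$ on $\Omega\times\Sp$ satisfies
\[
\int\E\log|D\Phi_\xi^{-\top}\eta|\,d\mu>0,\qquad\int\E\log J_{\Phi_\xi}\,d\mu=0 .
\]
\end{lemma}
\begin{proof}
The equality follows from \eqref{cob}, because $\log J_{\Phi_\xi}=\log\rho\circ\Phi_\xi-\log\rho$ is bounded.

Consider any nonzero stationary measure on $\Omega\times\Sp$. The support in $\Omega$ of its marginal is mapped into itself by every $\Phi_\xi$. By \eqref{span0} and the inverse function theorem this support is open, and hence it is all of $\Omega$. So the measure gives positive mass to $\mathcal O\times\Sp$.

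The vector fields of Lemma~\ref{lem:entropy} are $X_k=\widehat{\bm w}_k$, where
\[
\widehat{\bm w}(x,\eta)=\big(\bm w(x),\,-\Pi_\eta\nabla\bm w(x)^\top\eta\big),\qquad\Pi_\eta=I-\eta\otimes\eta .
\]
By \eqref{span1} we have $\mathcal O\times\Sp\subset Y_0$. Lemma~\ref{lem:entropy}(a) and the previous paragraph now give $\mu_s=0$. In view of \eqref{jac}, it remains to exclude the second alternative in Lemma~\ref{lem:entropy}(b).

Suppose that it holds. Let $A\in\mathfrak{sl}_d$ be symmetric. By \eqref{span1} there are smooth functions $c_i$ on $\mathcal O$ with $\sum_ic_i\bm v_i=0$ and $\sum_ic_i\nabla\bm v_i=A$. For $\psi\in C_c^\infty(\mathcal O)$ put $\varphi_i=\frac12c_i(x)\psi(x)\,\eta\cdot A\eta$. Since the $\bm v_i$ are divergence-free,
\[
\sum_i\widehat{\bm v}_i\varphi_i=\tfrac12(\eta\cdot A\eta)\,\nabla\cdot\Big(\psi\sum_ic_i\bm v_i\Big)-\psi|\Pi_\eta A\eta|^2=-\psi|\Pi_\eta A\eta|^2 .
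\]
Hence $\int\psi|\Pi_\eta A\eta|^2d\mu=0$. The symmetric trace-free matrices have no common eigenvector. Summing over a basis of them gives $\mu(\mathcal O\times\Sp)=0$, a contradiction.
\end{proof}

\subsubsection{Step 3: Estimate for $\E\B$ up to a compact term.}

Fix $M\ge2$ so that $M\lambda_\Gamma$ exceeds the supremum of $\big|\log|D\Phi_\xi(x)^{-\top}\eta|\big|$ over $Q\times\overline\Omega\times\Sp$.

\begin{lemma}\label{lem:garding}
There are $N$ and $C$ such that
\[
\E(\B_{\Phi^{(N)}}f,f)\ge2\|f\|^2-C\|f\|_{H^{-d}}^2\qquad\text{for all }f\in L^2(\Omega).
\]
\end{lemma}
\begin{proof}
Put $b_\Phi(x,\eta)=\log|D\Phi(x)^{-\top}\eta|+M\log J_\Phi(x)$. Then $b_{\Psi\circ\Phi}=b_\Phi+b_\Psi\circ\widehat\Phi$. Let $\mu$ be a stationary probability measure on the compact space $\overline\Omega\times\Sp$. Its restrictions to the invariant sets $\Gamma\times\Sp$ and $\Omega\times\Sp$ are stationary. Lemmas~\ref{lem:wall} and~\ref{lem:interior} and the choice of $M$ therefore give $\int\E b_{\Phi_\xi}\,d\mu>0$.

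We claim that $\E b_{\Phi^{(N)}}\ge3$ on $\overline\Omega\times\Sp$ for some $N$. Otherwise, for each $n$ there is a point $y_n$ with $\E b_{\Phi^{(n)}}(y_n)<3$. Let $\mu_n$ be the average of the laws of $\widehat{\Phi^{(j)}}(y_n)$ over $0\le j<n$. Then $\int\E b_{\Phi_\xi}\,d\mu_n<3/n$, and every weak limit point of $(\mu_n)$ is stationary. This contradicts the previous paragraph.

Write $\langle\eta\rangle=(1+|\eta|^2)^{1/2}$ for $\eta\in\R^d$. The symbol $\log\langle\eta\rangle$ of $\log\Lambda$ belongs to $S^{1/2}_{1,0}$. The change of variables theorem for pseudodifferential operators \cite[Theorem 18.1.17]{Hor} gives, for $f\in L^2(\Omega)$,
\[
\big|(\B_\Phi f,f)-(\operatorname{Op}(a_\Phi)f,f)\big|\le C\|f\|_{H^{-1/2}}\|f\|,\qquad
a_\Phi=\log\frac{\langle D\Phi^{-\top}\eta\rangle}{\langle\eta\rangle}+M\log J_\Phi .
\]
The maps $\Phi=\Phi^{(N)}$ and their inverses are bounded in every $C^m$. Hence $C$ is uniform, and the symbols $a_\Phi$ are bounded in $S^0_{1,0}$. By the claim and continuity, $\E a_{\Phi^{(N)}}\ge5/2$ for $x$ near $\overline\Omega$ and large $|\eta|$. G\aa rding's inequality \cite[Section 18.1]{Hor} gives
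\[
\operatorname{Re}(\operatorname{Op}(\E a_{\Phi^{(N)}})f,f)\ge\tfrac94\|f\|^2-C\|f\|_{H^{-d}}^2 .
\]
By interpolation, the remainder is at most $\frac14\|f\|^2+C\|f\|^2_{H^{-d}}$.
\end{proof}

\subsubsection{Step 4: Removal of the compact term.}

\begin{lemma}\label{lem:nofinite}
No nonzero finite-dimensional subspace of $L^2_0(\Omega)$ is invariant under all the maps $f\mapsto f\circ\Phi_\xi$.
\end{lemma}
\begin{proof}
Let the components of $\bm f=(f_1,\dots,f_m)$ be a real orthonormal basis of such a subspace. Then $\bm f\circ\Phi_\xi=O_\xi\bm f$ with orthogonal matrices $O_\xi$. Choose $\varphi_j\in C_c^\infty(\Omega)$ with $(f_i,\varphi_j)=\delta_{ij}$. The formula $(O_\xi)_{ij}=(f_i,\varphi_j\circ\Phi_\xi^{-1})$ shows that $O_\xi$ has partial derivatives at $\xi=0$. So for each $\bm w\in\mathcal W$ there is a skew-symmetric matrix $K_{\bm w}$ with
\begin{equation}\label{equiv}
\bm w\cdot\nabla\bm f=K_{\bm w}\bm f
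\end{equation}
in the sense of distributions. By \eqref{span0}, each $\partial_i\bm f$ is locally a smooth matrix times $\bm f$, so $\bm f$ is smooth in $\Omega$. Also $\bm w\cdot\nabla|\bm f|^2=0$ for all $\bm w\in\mathcal W$, so $|\bm f|$ is a positive constant.

Let $x_0\in\mathcal O$ and $\eta\in\Sp$. By \eqref{span1} we can choose $\bm w$ with $\bm w(x_0)=0$ and $\nabla\bm w(x_0)\eta=\eta$. Differentiating \eqref{equiv} at $x_0$ in the direction $\eta$ gives $\partial_\eta\bm f(x_0)=K_{\bm w}\partial_\eta\bm f(x_0)$. Skew-symmetry forces $\partial_\eta\bm f(x_0)=0$.

Thus $\nabla\bm f(x_0)=0$, and \eqref{equiv} gives $K_{\bm w}\bm f(x_0)=0$ for every $\bm w\in\mathcal W$. It follows that $\bm w\cdot\nabla(\bm f(x_0)\cdot\bm f)=0$ for every $\bm w\in\mathcal W$. So $\bm f(x_0)\cdot\bm f$ is the constant $|\bm f(x_0)|^2>0$, although it has mean zero.
\end{proof}

\begin{lemma}\label{lem:mourre}
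There is $n_0$ such that $\E(\B_{\Phi^{(n_0)}}f,f)\ge\|f\|^2$ for all $f\in L^2_0(\Omega)$.
\end{lemma}
\begin{proof}
The convolution kernel of $\Lambda^{-2d}$ is bounded. Hence there is a symmetric $k\in L^2_0(\Omega)\otimes L^2_0(\Omega)$ such that
\[
\|f\|_{H^{-d}}^2=\iint k(x,x')f(x)f(x')\,dx\,dx'\qquad\text{for }f\in L^2_0(\Omega).
\]
On this Hilbert tensor product define the contraction $\mathcal PF=\E\,F\circ(\Phi^{(N)}\times\Phi^{(N)})$, and put $k_m=m^{-1}\sum_{j<m}\mathcal P^jk$. By \eqref{cocycle}, independence and Lemma~\ref{lem:garding},
\[
\E(\B_{\Phi^{(mN)}}f,f)\ge2m\|f\|^2-C\sum_{j<m}\E\|\T_{\Phi^{(jN)}}f\|_{H^{-d}}^2\ge m\big(2-C\|k_m\|_{L^2(\Omega\times\Omega)}\big)\|f\|^2 .
\]
It suffices to show that $k_m\to0$.

By the mean ergodic theorem, $k_m$ converges in $L^2$ to a symmetric $k_*$ with $\mathcal Pk_*=k_*$. Expanding the square gives
\[
\E\|k_*\circ(\Phi^{(N)}\times\Phi^{(N)})-k_*\|_{L^2(\Omega\times\Omega)}^2=0 .
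\]
By continuity, the norm vanishes for all values of $\xi_0,\dots,\xi_{N-1}$. Setting all but one of them to zero shows that $k_*$ is invariant under every $\Phi_\xi\times\Phi_\xi$. The compact self-adjoint operator with kernel $k_*$ therefore commutes with every map $f\mapsto f\circ\Phi_\xi$. By Lemma~\ref{lem:nofinite} it has no nonzero eigenvalue, so $k_*=0$.
\end{proof}

\subsubsection{Step 5: Contraction in a weighted norm.}

For $0<\sigma\le1/(4M)$ and $\theta\in L^\infty(\Omega)$, define
\[
\|\theta\|_*=\|\Lambda^{-\sigma}(\rho^{-M\sigma}\theta)\| .
\]
The functions $\omega_\sigma=1_\Omega\,\rho^{M\sigma}$ are bounded in $W^{1,1}(\R^d)\cap L^\infty(\R^d)$, uniformly in $\sigma$. Hence $\|\omega_\sigma(\cdot+h)-\omega_\sigma\|^2\le C|h|$, and they are bounded in $H^{1/4}(\R^d)$. Since $\sigma\le1/8$ and $\rho^{-1/4}\in L^2(\Omega)$, we obtain
\begin{equation}\label{compare}
|(\theta,\varphi)|\le C\|\theta\|_*\|\varphi\|_{C^1(\overline\Omega)},\qquad\|\theta\|_*\le C\|\theta\|_{L^\infty}.
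\end{equation}
Moreover, by the definition of $J_\Phi$,
\begin{equation}\label{conj}
\|\T_\Phi\theta\|_*=\|\mathcal R_\Phi(\sigma)f\|,\qquad\text{where }f=\Lambda^{-\sigma}(\rho^{-M\sigma}\theta).
\end{equation}

\begin{lemma}\label{lem:contract}
If $\sigma$ is small enough, then every bounded $\theta\in L^2_0(\Omega)$ satisfies
\[
\E\|\T_{\Phi^{(n_0)}}\theta\|_*^2\le(1-\sigma)\|\theta\|_*^2 .
\]
\end{lemma}
\begin{proof}
We first show that the function $f$ in \eqref{conj} is close to $L^2_0(\Omega)$. By the consequence of \eqref{hardy} noted above, the family $\mathcal Z(z)=\Lambda^{-z}1_\Omega\Lambda^z$ is bounded and holomorphic for $|z|<1/4$. Since $\mathcal Z(\sigma)f=f$,
\[
\|f-1_\Omega f\|=\|(\mathcal Z(\sigma)-\mathcal Z(0))f\|\le C\sigma\|f\| .
\]
Next, $(f,\Lambda^\sigma\omega_\sigma)=\int_\Omega\theta=0$. As $\sigma\to0$,
\[
\|\Lambda^\sigma\omega_\sigma-1_\Omega\|\le C\sigma\|\omega_\sigma\|_{H^{1/4}}+\|\omega_\sigma-1_\Omega\|\longrightarrow0 .
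\]
So the distance from $f$ to $L^2_0(\Omega)$ is $o(1)\|f\|$, uniformly in $\theta$. The operators $\B_{\Phi^{(n_0)}}$ are uniformly bounded and do not depend on $\sigma$. Lemma~\ref{lem:mourre} thus gives $\E(\B_{\Phi^{(n_0)}}f,f)\ge(1-o(1))\|f\|^2$. By Lemma~\ref{lem:op}(a),
\[
\E\|\mathcal R_{\Phi^{(n_0)}}(\sigma)f\|^2\le(1-2\sigma+o(\sigma))\|f\|^2 .\qedhere
\]
\end{proof}

\subsubsection{Step 6: Estimate for $\|\theta(t)\|_{-1}$.}

Fix $\sigma$ as in Lemma~\ref{lem:contract}. The numbers $M$, $n_0$ and $\sigma$ depend only on the family $(\Phi_\xi)$, and not on $T$ or the rounding. Put $t_j=jn_0T$ and $\theta_j=\theta(t_j)$. Let $\mathcal F_j$ be the $\sigma$-algebra generated by the $\xi_n$ with $n<jn_0$. The flow of $\bm y$ from $t_j$ to $t_{j+1}$ can be written as
\begin{equation}\label{factor}
\Psi_j\circ\Xi_j,\qquad\Xi_j=\Phi_{\xi_{(j+1)n_0-1}}\circ\dots\circ\Phi_{\xi_{jn_0}},\qquad\Psi_j\in\mathcal G .
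\end{equation}
The map $\Xi_j$ has the law of $\Phi^{(n_0)}$ and is independent of $\mathcal F_j$, while $\theta_j$ is $\mathcal F_j$-measurable. The maps $\Phi_\xi$, $\widetilde\Phi_n$ and their inverses are uniformly bounded in $C^3$. By Lemma~\ref{lem:stroke}(c) we can therefore fix $T_0$ and $\delta$ so that $\|\Psi_j-\id\|_{C^2}\le\varepsilon_0$ for all $T\ge T_0$, all $j$ and all samples. In the quasi-steady model only $\delta$ has to be chosen.

Let $\kappa=0$ and let $\theta_0\in L^2_0(\Omega)$ be bounded. By \eqref{conj} and Lemmas~\ref{lem:op}(b) and~\ref{lem:contract},
\[
\E\big[\|\theta_{j+1}\|_*^2\,\big|\,\mathcal F_j\big]\le e^{\sigma/2}(1-\sigma)\|\theta_j\|_*^2\le e^{-\sigma/2}\|\theta_j\|_*^2 .
\]
With \eqref{compare} this gives
\begin{equation}\label{corr}
\E|(\theta_j,\varphi)|^2\le Ce^{-\sigma j/2}\|\theta_0\|_{L^\infty}^2\|\varphi\|_{C^1}^2 .
\end{equation}

It remains to treat all data at once. Let $\mathcal S_t$ be the unitary operator $\theta_0\mapsto\theta(t)$ on $L^2_0(\Omega)$. Let $\mathcal A=(1-\Delta_{\rm Neu})^{1/2}$ on the same space, with orthonormal eigenfunctions $\phi_i$ and eigenvalues $\alpha_i\ge ci^{1/d}$. Since $d\le3$, we have $\|\phi_i\|_{C^1}\le C\|\phi_i\|_3\le C\alpha_i^3$ and $\sum_i\alpha_i^{-4}<\infty$. Summing \eqref{corr} over pairs of eigenfunctions, we get for the Hilbert--Schmidt norm
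\[
\E\|\mathcal A^{-5}\mathcal S_{t_j}\mathcal A^{-5}\|_{\rm HS}^2\le Ce^{-\sigma j/2}.
\]
By the three lines theorem, $\|\mathcal A^{-1}\mathcal S_t\mathcal A^{-1}\|\le\|\mathcal A^{-5}\mathcal S_t\mathcal A^{-5}\|^{1/5}$. Hence
\[
D_0=\sup_je^{\sigma j/40}\|\mathcal A^{-1}\mathcal S_{t_j}\mathcal A^{-1}\|\qquad\text{satisfies}\qquad\E D_0^{10}\le C\sum_je^{-\sigma j/4}<\infty .
\]
Thus $\|\theta_j\|_{-1}\le D_0e^{-\sigma j/40}\|\theta_0\|_1$ for all $\theta_0\in H^1(\Omega)\cap L^2_0(\Omega)$. For $t\in[t_j,t_{j+1}]$, the flow from $t_j$ to $t$ has a uniformly bounded Lipschitz constant, so $\|\theta(t)\|_{-1}\le C\|\theta_j\|_{-1}$. This proves Theorem~\ref{main}(a) with $\gamma=\sigma/(40n_0)$ and $D=CD_0$.

\subsubsection{Step 7: Estimate for $\|\theta(t)\|_0$ when $\kappa>0$.}

In this step constants may depend on $T$, but not on $\kappa$. Put $\ell=\sqrt\kappa$. For $\varphi\in H^1(\Omega)$ define
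\[
L\varphi=\big(\log(\ell\Lambda)\varphi\big)\big|_\Omega+M\log(\rho/\ell)\,\varphi,\qquad\mathcal L(\varphi)=(L\varphi,\varphi).
\]
The operator $L$ is symmetric. By \eqref{hardy}, the zero extension of $\varphi$ lies in the domain of $\log\Lambda$, and so
\begin{equation}\label{Lincr}
\mathcal L(\T_\Phi\varphi)-\mathcal L(\varphi)=(\B_\Phi\varphi,\varphi)\qquad\text{for }\Phi\in\mathcal G .
\end{equation}

\begin{lemma}\label{lem:split}
We can write $L\varphi=\varphi_1+\varphi_2$ with
\[
\|\varphi_1\|_0\le C|\log\kappa|\,\|\varphi\|_0,\qquad
\ell\|\varphi_1\|_1+\|\varphi_2\|_0\le C\big(\|\varphi\|_0+|\log\kappa|\,\ell\|\varphi\|_1\big).
\]
\end{lemma}
\begin{proof}
Write $\log=\log^+-\log^-$ and take, on $\Omega$,
\[
\varphi_1=-\log^-(\ell\Lambda)\varphi+M\log(1+\rho/\ell)\varphi,\qquad
\varphi_2=\log^+(\ell\Lambda)\varphi-M\log(1+\ell/\rho)\varphi .
\]
The bounds for $\varphi_1$ follow from $\log^-(\ell\Lambda)\le|\log\ell|$ and $\ell\Lambda\log^-(\ell\Lambda)\le1$, together with $\log(1+\rho/\ell)\le C|\log\kappa|$ and $\ell|\nabla\log(1+\rho/\ell)|\le C$. Since $\log(1+s)\le Cs^{1/4}$, inequality \eqref{hardy} gives
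$\|\varphi_2\|_0\le C\ell^{1/4}\|\varphi\|_{1/4}\le C(\|\varphi\|_0+\ell\|\varphi\|_1)$.
\end{proof}

Test \eqref{AD} with $\theta$ and with $-\Delta\theta$. Since $\bm y\cdot\bm n=0$ and $\partial_{\bm n}\theta=0$,
\[
\frac d{dt}\|\theta\|_0^2=-2\kappa\|\nabla\theta\|_0^2,\qquad\frac d{dt}\|\nabla\theta\|_0^2\le C\|\nabla\theta\|_0^2 .
\]
Put $G_j=\|\theta_j\|_1$ for $j\ge1$. With Poincar\'e's inequality, these relations give
\begin{equation}\label{diss}
\kappa G_j^2\le C\big(\|\theta_{j-1}\|_0^2-\|\theta_j\|_0^2\big),\qquad\|\theta(t)\|_1\le CG_j\quad\text{for }t_j\le t\le t_{j+1}.
\end{equation}

Let $\widetilde\theta=\T_{\Psi_j\circ\Xi_j}\theta_j$ be the result of transport without diffusion, and let $e=\theta_{j+1}-\widetilde\theta$. Then $\|\widetilde\theta\|_1+\|e\|_1\le CG_j$. If a test function $\psi(t)$ is transported by $\bm y$, then $\frac d{dt}(\theta,\psi)=-\kappa(\nabla\theta,\nabla\psi)$. Hence
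\[
\|e\|_{-1}\le C\ell^2G_j,\qquad\|e\|_0\le\|e\|_{-1}^{1/2}\|e\|_1^{1/2}\le C\ell G_j .
\]
We apply Lemma~\ref{lem:split} to $\varphi=\theta_{j+1}+\widetilde\theta$ and use Young's inequality:
\begin{align*}
|\mathcal L(\theta_{j+1})-\mathcal L(\widetilde\theta)|=|(e,L\varphi)|
&\le C\ell G_j\big(\|\theta_j\|_0+|\log\kappa|\,\ell G_j\big)\\
&\le\tfrac14\|\theta_j\|_0^2+C|\log\kappa|\,\kappa G_j^2 .
\end{align*}
On the other hand, \eqref{Lincr}, \eqref{cocycle} and Lemmas~\ref{lem:op}(b) and~\ref{lem:mourre} give
\[
\E\mathcal L(\widetilde\theta)-\E\mathcal L(\theta_j)\ge\E(\B_{\Xi_j}\theta_j,\theta_j)-\tfrac14\E\|\theta_j\|_0^2\ge\tfrac34\E\|\theta_j\|_0^2 .
\]
Consequently
\[
\tfrac12\E\|\theta_j\|_0^2\le\E\mathcal L(\theta_{j+1})-\E\mathcal L(\theta_j)+C|\log\kappa|\,\kappa\,\E G_j^2 .
\]

Fix $i\ge0$ and sum over $i<j\le i+m$. By Lemma~\ref{lem:split} and \eqref{diss}, we have $|\mathcal L(\theta_j)|\le C|\log\kappa|\,\|\theta_i\|_0^2$ for $j>i$, and $\sum_{j>i}\kappa G_j^2\le C\|\theta_i\|_0^2$. Since $\|\theta(t)\|_0$ is nonincreasing,
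\[
m\,\E\|\theta_{i+m}\|_0^2\le C|\log\kappa|\,\E\|\theta_i\|_0^2 .
\]
So the expected energy is at least halved every $m=\lceil2C|\log\kappa|\rceil$ blocks. This proves Theorem~\ref{main}(b). \qed

\section{Examples}\label{sec:ex}

The first example is a concrete protocol. The second shows that the control has to reach every part of the wall.

\begin{example}
Let $\Omega$ be the unit disc, with polar angle $\vartheta$ and unit tangent $\bm\tau$. For any $a>0$, the wall velocity
\[
\bm g(\xi)=a\Big(\xi^1+\sum_{k\ge1}2^{-k}\big(\xi^{2k}\cos k\vartheta+\xi^{2k+1}\sin k\vartheta\big)\Big)\bm\tau
\]
satisfies (A1) and (A2). Truncating the series at a sufficiently high frequency is a $\delta$-rounding. Hence Theorem~\ref{main} applies, at any viscosity, to strokes made of finitely many Fourier modes with independent uniform amplitudes.
\end{example}

\begin{example}
Let $\bm y$ be divergence-free, tangent to $\Gamma$, and bounded in $C^2(\overline\Omega)$ uniformly in time. Suppose that $\bm y=0$ for all times on a nonempty relatively open set $\Gamma_0\subset\Gamma$. We show that, for $\kappa=0$ and some smooth $\theta_0$ of mean zero,
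\[
\|\theta(t)\|_{-1}\ge c(1+t)^{-3/2}.
\]
The mechanism is the one described in \cite{Gou}.

Fix $x_*\in\Gamma_0$ and a small $r>0$. By \eqref{shear}, we have $|\bm y|\le C\rho$ and $|\bm y\cdot\nabla\rho|\le C\rho^2$ in $\Omega\cap B(x_*,2r)$. Choose $\theta_0$ equal to $1$ on this set, and put $h=c_1/(1+t)$ with $c_1$ small. Follow a trajectory backward from time $t$, starting in $B(x_*,r)\cap\{0<\rho<h\}$. While it stays in the larger ball, $|\frac d{ds}\rho^{-1}|\le C$. Thus $\rho\le2h$ along it, and it travels a distance of at most $2Cht<r$. It never leaves the larger ball, so $\theta(t)=1$ at its starting point.

Now take $\varphi=\psi\,(1-\rho/h)^+$, where $0\le\psi\in C_c^\infty(B(x_*,r))$ and $\psi(x_*)=1$. Then $(\theta(t),\varphi)\ge ch$ and $\|\varphi\|_1\le Ch^{-1/2}$, which gives the lower bound.
\end{example}

\section{Conclusion}

We have shown that tangential motion of the wall is enough to mix a Navier--Stokes fluid exponentially fast in any smooth bounded container in two or three dimensions. The same motion dissipates a diffusive scalar on the time scale $|\log\kappa|$. The transposition argument for tangential data supplies the interior motions that the proof needs, and the logarithm of the distance to the wall compensates for the loss of stretching at the boundary.

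The rate $\gamma$, the pause $T_0$ and the number of strokes come from compactness arguments and are not explicit. Our proof also does not cover time-periodic protocols, stirring without pauses when inertia is present, or domains with corners. We leave these questions open.

\end{document}
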